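\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathsf p}

\title[Colored Jones Polynomials and Signature Jumps]{Colored Jones Polynomials at Alexander Roots and the Signature of a Knot}
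\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The colored Jones polynomials of a knot determine its Alexander
polynomial $\Delta_K$, and hence the points of the unit circle where
the Levine--Tristram signature can jump. We give a formula for the
jumps. Let $e^{2\pi i\alpha_0}$ be a simple root of $\Delta_K$, and
suppose that the zero surgery on $K$ has no irreducible $SU(2)$
representation with meridian trace $2\cos\pi\alpha_0$. We evaluate the
colored Jones polynomials at $e^{2\pi i/k}$ and average over the colors
$r$ with $r/k$ near $\alpha_0$. The averages converge to one of the two
boundary values $1/(y\pm i0)$ of the pole of $1/\Delta_K$, and the sign
is that of the signature jump. The proof combines an inhomogeneous
skein identity, obtained from $\mathfrak{gl}(2|1)$, with an estimate
that confines the frequencies of the colored Jones function to a
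half-line. As a result, the colored Jones polynomials determine the
signature function among knots whose Alexander roots on the unit circle
all satisfy these two conditions. This answers a question of
Garoufalidis for such knots.
\end{abstract}
\maketitle

\section{Introduction}

Let $J_{K,r}(Q)$ be the Jones polynomial of a knot $K\subset S^3$ in the
$r$-dimensional color, with framing zero and value one on the unknot.
Let $\Delta_K$ be the symmetric Alexander polynomial with
$\Delta_K(1)=1$, and let $\sigma_K$ be the Levine--Tristram signature.
In our conventions the right-handed trefoil has
$J_{K,2}=Q^{-1}+Q^{-3}-Q^{-4}$ and $\sigma_K(-1)=-2$.

The sequence $(J_{K,r})_r$ determines $\Delta_K$. Its expansion at
$Q=1$, with $x=Q^r$ held fixed, begins with $1/\Delta_K(x)$
\cite{MM,Rozansky,BG}. The function $\sigma_K$ vanishes near $1$ and
can jump only at roots of $\Delta_K$, so the colored Jones polynomials
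locate its possible jumps. Whether they also determine the jumps is the
question in the title of Garoufalidis's paper \cite{Garoufalidis}, where
a formula for the signature function in terms of the colored Jones
function is described as a long-standing problem. For knots whose roots
on the unit circle are simple, he conjectured a formula involving the
next term of the expansion, and he verified it for torus knots and for
knots with at most eight crossings.

We find the jump in a different place, namely in the side on which the
colored Jones function passes the pole of $1/\Delta_K$. For the trefoil,
\[
 \frac1{\Delta_K(x)}=\frac{x^{-1}+x^{-2}}{1+x^{-3}}
                    =\frac{x+x^2}{1+x^3}.
\]
The colored Jones polynomials of the right-handed trefoil deform the
expansion in powers of $x^{-1}$, and those of its mirror image deform
the expansion in powers of $x$. On the unit circle these two series are
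different distributions. Their difference is supported at the roots of
$\Delta_K$, where the two knots have opposite signature jumps.

\subsection{The boundary value at a simple root}

Let $\pi$ be the knot group, with meridian $\mu$ and longitude
$\lambda$, and put $d_K(\alpha)=\Delta_K(e^{2\pi i\alpha})$.

\begin{definition}
A zero $\alpha_0\in(0,\frac12)$ of $d_K$ is \emph{admissible} if it is
simple and there is no irreducible representation $\rho:\pi\to SU(2)$
with
\[
 \rho(\lambda)=1,\qquad \tr\rho(\mu)=2\cos\pi\alpha_0.
\]
The knot is \emph{admissible} if all zeros of $d_K$ in $(0,\frac12)$
are admissible.
\end{definition}

At a simple zero, an arc of irreducible $SU(2)$ characters leaves the
line of abelian characters \cite{FK}. Admissibility says that no
irreducible character has the same boundary holonomy as the point where
this happens. As $\alpha$ increases through a simple zero $\alpha_0$,
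the function $\sigma_K(e^{2\pi i\alpha})$ changes by
$2\varepsilon_K(\alpha_0)$, where $\varepsilon_K(\alpha_0)=\pm1$.

\begin{maintheorem}[Boundary value at an Alexander root]\label{main:limit}
Let $\alpha_0$ be an admissible zero of $d_K$. For every Schwartz
function $\varphi$ on $\mathbb R$, as $k\to\infty$,
\begin{multline*}
 \frac1k\sum_{r=1}^{k-1}
 \varphi\Bigl(k^{2/5}\Bigl(\frac rk-\alpha_0\Bigr)\Bigr)
 J_{K,r}(e^{2\pi i/k})\\
 =\frac1{d_K'(\alpha_0)}
 \left(\mathrm{p.v.}\!\int_{\mathbb R}\frac{\varphi(y)}y\,dy
       -\pi i\,\varepsilon_K(\alpha_0)\varphi(0)\right)+O(k^{-1/5}).
\end{multline*}
\end{maintheorem}

The expression in parentheses is the distribution
$1/(y+i\varepsilon_K(\alpha_0)0)$ applied to $\varphi$. For even
$\varphi$ the principal value vanishes and only the jump remains.

\begin{maintheorem}[The signature from the colored Jones polynomials]
\label{main:signature}
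Let $K$ be admissible. If $0<\alpha\le\frac12$ and $d_K(\alpha)\ne0$,
then
\[
 \sigma_K(e^{2\pi i\alpha})
 =\frac{2i}{\pi}
 \sum_{\substack{0<\alpha_0<\alpha\\ d_K(\alpha_0)=0}}d_K'(\alpha_0)
 \lim_{k\to\infty}\frac1k\sum_{r=1}^{k-1}
 e^{-k^{4/5}(r/k-\alpha_0)^2}J_{K,r}(e^{2\pi i/k}).
\]
In particular, two admissible knots with the same colored Jones
polynomials have the same signature function away from the roots of
their common Alexander polynomial.
\end{maintheorem}

These theorems do not settle Garoufalidis's question for all knots.
Like his conjecture, they exclude multiple roots, and they also require
the condition on $SU(2)$ representations. Example~\ref{ex:five} shows
that the formula of Theorem~\ref{main:limit} can fail without that
condition. We neither prove nor use his conjectured formula.

\subsection{Earlier work on the asymptotics}

Garoufalidis and L\^e \cite{GL} proved that the colored Jones
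polynomials converge to $1/\Delta_K$ for small values of $r\log Q$.
Rozansky \cite{Rozansky} separated the abelian and irreducible
contributions for torus knots. Charles and March\'e \cite{CM}
conjectured the asymptotics of the knot state at abelian characters that
avoid both the roots of $\Delta_K$ and the boundary holonomies of
irreducible representations. They proved their conjecture for torus
knots and for the figure-eight knot. Admissibility is the analogue of
their hypothesis at a root. For a family of twist knots, Fang \cite{Fang}
found transition profiles near an Alexander root for an analytic
interpolation of the colors.

\subsection{Two equations for the colored Jones function}

Put $t=r/k-\alpha_0$, and let $\pp$ be the difference operator in $r$
that quantizes the longitude. We show that the sequence
$J=J_{K,r}(e^{2\pi i/k})$ has two properties near $t=0$.

The first is an approximate inhomogeneous equation
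\begin{equation}\label{eq:intro-equation}
 d_K'(\alpha_0)(t+b\,\pp+\cdots)J=1,\qquad b\in\mathbb R.
\end{equation}
Its source is the triviality of the $\mathfrak{gl}(2|1)$ invariant in a
symmetric color. We restrict that invariant to $\mathfrak{gl}_2$ in the
manner of Jaeger's composition product \cite{Jaeger} and obtain an exact
identity for links in the knot exterior. Passing from such links to
difference operators in the color goes back to Frohman, Gelca and Lofaro
\cite{FGL}. Berest and Samuelson \cite{BS} related inhomogeneous
recurrences to the skein module of the unknot.

Equation \eqref{eq:intro-equation} fixes the limit of $J$ up to a
multiple of a delta function. The second property fixes the multiple. To
first order on the character variety, $2-\tr\gamma=\kappa p$ for a
suitable loop $\gamma$, where $p$ is the classical limit of $\pp$. The
sign of $\kappa$ is governed by the Seifert form. At $Q=e^{2\pi i/k}$,
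unitarity makes $\tr\gamma$ behave as a quantity in $[-2,2]$. Hence $J$
has no frequencies on the side where $\kappa p$ would be negative.

\subsection{Organization of the paper}

Section~\ref{sec:characters} describes the character ring near an
admissible root. Section~\ref{sec:skein} proves the skein identity, and
Section~\ref{sec:estimates} derives the two properties above.
Section~\ref{sec:limit} solves the resulting equation and proves the
main theorems. Section~\ref{sec:examples} gives examples.

\section{Characters near an Alexander root}\label{sec:characters}

In this section we compute the character ring to first order at the
abelian character of a simple root. We then express admissibility
through a single positive polynomial.

Fix an admissible zero $\alpha_0$, and put $\omega=e^{2\pi i\alpha_0}$
and $\varepsilon=\varepsilon_K(\alpha_0)$. Orient $\lambda$ so that
$\lambda\mu$ is the longitude of framing one, and write $|g|\in\Z$ for
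the abelianization, with $|\mu|=1$. The ring
$R=\C[\operatorname{Hom}(\pi,SL_2)]^{SL_2}$ is generated by finitely
many trace functions. With $m=e^{\pi i(\alpha_0+t)}$, put
\[
 B=R\otimes_{\C[\tr\mu]}\C\{t\},\qquad \tr\mu\longmapsto m+m^{-1}.
\]
Let $\mathcal Y$ be the scheme over $\C\{t\}$ of representations with
$\rho(\mu)=\diag(m,m^{-1})$. Since $m-m^{-1}$ is a unit, $B$ is the
ring of functions on $\mathcal Y$ invariant under the diagonal torus.
On $\mathcal Y$ we have $\rho(\lambda)=\diag(l,l^{-1})$ with $l\in B$.
Define
\[
 p=(l-1)/i,\qquad \nn=(t,p)\subset B.
\]
Let $\rho_0$ be the diagonal representation at $t=0$, let $\chi_0$ be
its character, and let $\mm\subset B$ be the maximal ideal of $\chi_0$.

The first lemma is an infinitesimal form of the bifurcation studied in
\cite{FK,Herald,HK}. We need it for the scheme, and with its sign.

\begin{lemma}\label{lem:tangent}
We have $\mm=\nn+\mm^2$. There are $\gamma\in[\pi,\pi]$ and a real
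number $\kappa\ne0$ such that
\[
 2-\tr\gamma\equiv\kappa p\pmod{\mm^2}.
\]
Moreover $\sgn\kappa=\varsigma\varepsilon$, where the sign $\varsigma$
does not depend on $K$ or $\alpha_0$.
\end{lemma}

\begin{proof}
Because the root is simple, $H^1(\pi;\C_\omega)$ has dimension one. It
is spanned by a cocycle $z$ with
\[
 z(gg')=z(g)+\omega^{|g|}z(g'),\qquad z(\mu)=0.
\]
The tangent space of $\mathcal Y$ at $\rho_0$ is spanned by the abelian
direction, by $z$ in the upper right entry, and by $\bar z$ in the lower
left entry. The completed local ring is therefore a torus-equivariant
quotient of $\C[[t,Z,W]]$, where $Z$ and $W$ have opposite weights. The
completion of $B$ at $\mm$ is its invariant part \cite{Luna}, so $t$
and $ZW$ span $\mm/\mm^2$. Invariants of order at least three in
$t,Z,W$ lie in the square of the maximal ideal.

For $g\in[\pi,\pi]$ we have $\rho(g)=1+N(g)$ to first order, where
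\[
 N(g)=\begin{pmatrix}0&Zz(g)\\ W\bar z(g)&0\end{pmatrix}.
\]
Choose $\gamma\in[\pi,\pi]$ with $z(\gamma)\ne0$. Then
\begin{equation}\label{eq:u}
 2-\tr\gamma=\det(\rho(\gamma)-1)\equiv-|z(\gamma)|^2ZW\pmod{\mm^2}.
\end{equation}
Write $\lambda=\prod_j[a_j,b_j]$ in standard generators of a Seifert
surface $\Sigma$. To second order,
$\rho(\lambda)=1+\sum_j[N(a_j),N(b_j)]$. Thus
\[
 l-1\equiv c\,ZW\pmod{\mm^2},\qquad
 c=\sum_j\bigl(z(a_j)\bar z(b_j)-z(b_j)\bar z(a_j)\bigr).
\]

It remains to compare $c$ with the jump. Let $A$ be the Seifert matrix
in this basis and put
\[
 H(\alpha)=(1-e^{2\pi i\alpha})A+(1-e^{-2\pi i\alpha})A^T.
\]
On the complement of $\Sigma$, the cocycle $z$ is the linking number
with a nonzero class $v\in H_1(\Sigma;\C)$. Its restrictions to the two
sides of $\Sigma$ are $Av$ and $A^Tv$, and they differ by the factor
$\omega$. Transposing $A$ does not change the signature of $H$, so we
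may label the sides so that $A^Tv=\omega Av$. Then $H(\alpha_0)v=0$, and
with $\Omega=A-A^T$ we have
\[
 (1-\omega)Av=\Omega v,\qquad H'(\alpha_0)v=2\pi i\,\Omega v.
\]
The matrix $\Omega$ is the standard symplectic matrix up to sign. Hence
\[
 \frac ci=\pm\frac{\bar v^TH'(\alpha_0)v}{2\pi|1-\omega|^2},
\]
with a sign fixed by our orientation conventions. Since $\det H$ has a
simple zero at $\alpha_0$, exactly one eigenvalue vanishes there, and it
crosses zero transversely. So $\bar v^TH'(\alpha_0)v$ is nonzero and
has sign $\varepsilon$. Together with \eqref{eq:u}, this proves all
three assertions.
\end{proof}

\begin{lemma}\label{lem:elliptic}
There are $\gamma_1=\gamma,\gamma_2,\ldots,\gamma_n\in\pi$ whose traces
$x_1,\ldots,x_n$ generate $R$, and a polynomial $E$ in $n$ variables,
such that
\[
 E>0\ \text{ on }[-2,2]^n,\qquad E(x_1,\ldots,x_n)\,\mm\subset\nn.
\]
\end{lemma}

\begin{proof}
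By Lemma~\ref{lem:tangent} and Nakayama's lemma, $\chi_0$ is an isolated
reduced point of $\operatorname{Spec}B/\nn$. Thus $B/\nn=\C\times B'$,
and $B'$ is a quotient of $R$. A reducible character of a knot group is
determined by $\tr\mu$. The points of $\operatorname{Spec}B'$ are
therefore irreducible characters with $\rho(\lambda)=1$ and
$\tr\rho(\mu)=2\cos\pi\alpha_0$.

An irreducible subgroup of $SL_2(\C)$ with bounded traces is bounded,
and hence conjugate into $SU(2)$. By admissibility, every point of
$\operatorname{Spec}B'$ has some trace outside $[-2,2]$. The points at
which a given finite generating set of traces lies in $[-2,2]$ form a
compact set. After adding finitely many loops, we may therefore assume
that the closed subscheme $\operatorname{Spec}B'\subset\C^n$ misses
$[-2,2]^n$.

Let $f_1,f_2,\ldots$ be finitely many generators of its ideal, and put
$E=\sum_jf_j\bar f_j$, where the bar conjugates coefficients. Then $E$
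is positive on the cube and vanishes in $B'$. Since $\mm$ vanishes in
the factor $\C$, the product $E\mm$ vanishes in $B/\nn$.
\end{proof}

\section{An inhomogeneous skein identity}\label{sec:skein}

In this section $q=e^\hbar$ is generic and $Q=q^2$. We construct a
combination of links in the knot exterior whose insertion turns every
colored Jones polynomial into the constant one.

Let $M$ be the exterior of $K$. For a framed link $s\subset M$, let
$F_s(r)$ be the $U_q(\mathfrak{sl}_2)$ invariant of $K\cup s$, with $K$
in color $r$ and $s$ in color two. Put
\[
 J_s(r)=F_s(r)/[r],\qquad [r]=\frac{q^r-q^{-r}}{q-q^{-1}}.
\]
The empty link gives $J(r)=J_{K,r}(Q)$. After each component of $s$ is
multiplied by $-1$, these invariants satisfy the Kauffman relations with
parameter $-q^{1/2}$. At $q^{1/2}=1$ the skein module of $M$ is the
ring $R$, and a link corresponds to the product of the traces of its
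components \cite{Bullock,PS}. We call this product the \emph{class} of
the link.

Place the curves $\mu$, $\lambda$ and $\lambda'=\lambda\mu$ on a torus
close to $K$, with the framing of that torus. The twist in color $r$ is
$q^{(r^2-1)/2}$, and the fusion rule gives
\begin{align}
 F_{s\cup\mu}(r)&=(q^r+q^{-r})F_s(r),\label{eq:meridian}\\
 F_{s\cup\lambda}(r)&=F_s(r+1)+F_s(r-1),\notag\\
 F_{s\cup\lambda'}(r)&=q^{r+1/2}F_s(r+1)+q^{-r+1/2}F_s(r-1).\notag
\end{align}
Consequently
\begin{equation}\label{eq:shift}
 F_s(r+1)=\frac{q^{-1/2}F_{s\cup\lambda'}(r)-q^{-r}F_{s\cup\lambda}(r)}
               {q^r-q^{-r}}.
\end{equation}
When $q^r=m$ and $q^{1/2}=1$, the combination of curves on the right has
class $l\in B$.

\begin{lemma}\label{lem:mmr}
There are power series $f_{s,j}$ with
\[
 J_s(r)=\sum_{j\ge0}\hbar^jf_{s,j}(\hbar r),\qquad
 f_{s,0}(T)=\frac{s(\chi^T)}{\Delta_K(e^{2T})}.
\]
Here $s(\chi^T)$ is the value of the class of $s$ at the abelian
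character with $\tr\mu=2\cosh T$.
\end{lemma}

\begin{proof}
For the empty link this is the Melvin--Morton--Rozansky theorem
\cite{BG}. Let $\mathfrak t\subset R$ be the ideal of the trivial
character. A deformation of the trivial representation over an Artinian
local $\C$-algebra has nilpotent image, so it factors through
$H_1(M)=\Z$. Hence $R/\mathfrak t^d$ is generated by $\tr\mu$ for every
$d$.

We apply this repeatedly in the skein module. Modulo $\hbar^d$, the link
$s$ equals $\sum_j\hbar^jP_j(\mu)$, with polynomials $P_j$, plus terms
containing $d$ disjoint factors of the form $(\text{knot}-2)$. Here
$P_0(\tr\mu)$ agrees with the class of $s$ modulo $\mathfrak t^d$. Each
order of $\hbar$ in the $R$-matrix expansion involves at most two
components, and a factor $(\text{knot}-2)$ that is not involved
contributes zero. The extra terms are therefore $O(\hbar^{d/2})$. By
\eqref{eq:meridian},
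\[
 J_s(r)=\sum_j\hbar^jP_j(2\cosh\hbar r)\,J(r)+O(\hbar^{d/2})
\]
for every $r$. Letting $d$ increase proves the lemma.
\end{proof}

\begin{proposition}\label{prop:source}
There are finitely many framed links $s_j\subset M$ and functions
$c_j\in\mathbb Q(y^{1/2},q^{1/2})$, regular at $q^{1/2}=1$ for
$y\ne0,\pm1$, such that
\begin{equation}\label{eq:source}
 \sum_jc_j(q^r,q)J_{s_j}(r)=1\qquad(r\ge2).
\end{equation}
They can be chosen so that $c_j(y^{-1},q)=c_j(y,q)$ and
\begin{equation}\label{eq:source-abelian}
 \sum_jc_j(e^T,1)\,s_j(\chi^T)=\Delta_K(e^{2T}).
\end{equation}
\end{proposition}

\begin{proof}
Let $V$ be the two-dimensional representation. Let $\check R$ be its
$\mathfrak{gl}_2$ braiding, with eigenvalues $q$ and $-q^{-1}$, and let
$\mathsf K$ be its pivot. The standard $R$-matrix of
$\mathfrak{gl}(2|1)$ on $\mathbb V=V\oplus\C\psi$ extends $\check R$ by
\[
 v\otimes\psi\mapsto\psi\otimes v,\qquad
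 \psi\otimes v\mapsto v\otimes\psi+(q-q^{-1})\psi\otimes v,\qquad
 \psi\otimes\psi\mapsto-q^{-1}\psi\otimes\psi.
\]
It satisfies the same Hecke relation. For the pivot
$q^{-1}\mathsf K\oplus(-q^{-2})$, the partial traces of
$\check R^{\pm1}$ are $q^{\pm1}$, and the trace of the identity is one.
The one-dimensional solution $\check R=q$ has the same Markov
parameters.

Present $K$ as the closure of a braid of writhe zero, color it by the
quantum symmetric power $S^r\mathbb V$, and close all strands but one.
The result is a scalar that is computed in the Hecke algebra from the
Markov parameters. It can therefore be evaluated in the one-dimensional
solution, where it equals one.

We now write the same scalar in terms of $V$. In the quantum symmetric
algebra, $\psi v=qv\psi$ and $\psi^2=0$, so
\[
 S^r\mathbb V=S^rV\oplus(S^{r-1}V)\psi.
\]
The pivot acts on the two summands by $q^{-r}$ and $-q^{-r-1}$ times the
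$\mathfrak{sl}_2$ pivots. To compute a positive crossing, represent the
summands by symmetric tensors in $V$, with $\psi$ in the last position.
The terms in which each cable keeps its $\psi$ give the
$\mathfrak{gl}_2$ braidings, multiplied by $-q^{-1}$ if both cables
contain $\psi$.

The only other nonzero term occurs when the first cable contains $\psi$
and the second does not. The vector $\psi$ can then be exchanged with
the $j$th strand of the second cable. The remaining crossings of that
strand are absorbed by the symmetrizer, and $\psi$ is moved to the last
position. Each of these operations contributes $q^{r-j}$. The total
coefficient is
\[
 (q-q^{-1})\sum_{j=1}^rq^{2(r-j)}=q^{2r-1}-q^{-1}.
\]
It multiplies a crossing of two copies of $S^{r-1}V$ in which one extra
strand $V$ passes from the second cable to the first. The crossing is
thus block triangular, and its inverse is built from the same
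operations.

The $\mathfrak{gl}_2$ braiding of $S^aV$ and $S^{a'}V$ is $q^{aa'/2}$
times the $\mathfrak{sl}_2$ braiding. The parts of these exponents that
are quadratic in $r$ cancel, because the writhe is zero. Restrict the
open strand to $S^rV$ and take its quantum trace. This expresses $[r+1]$
as a finite sum of $\mathfrak{sl}_2$ networks, with coefficients in
$\Z[q^{\pm r/2},q^{\pm1/2}]$. Each network consists of $K$ colored by
$S^{r-1}V$, some closed strands colored by $V$, and projectors from
$S^{r-1}V\otimes V$ onto $S^rV$. The list of diagrams does not depend on
$r$. Each projector equals
\[
 \frac{Y-q^{-r-1}}{q^{r-1}-q^{-r-1}},
\]
where $Y$ winds the strand $V$ once around $K$. Substituting this
expression replaces the networks by links in $M$. Dividing by $[r+1]$
gives \eqref{eq:source}.

After denominators are cleared, \eqref{eq:source} is an identity of
series in $\hbar$ whose coefficients are polynomials in $r$. The
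coefficients of $J_s(r)$ are even in $r$. We may therefore replace
$c_j(y,q)$ by $c_j(y^{-1},q)$, and then average the two identities.
Finally, put $T=\hbar r$ and take the leading term in
Lemma~\ref{lem:mmr}. This gives \eqref{eq:source-abelian}.
\end{proof}

\section{Estimates at roots of unity}\label{sec:estimates}

We now convert the relations of Section~\ref{sec:characters} into
estimates. The loops $\gamma_i$ receive colors of their own, so that
their traces become difference operators that can be inverted.

From now on
\[
 q=e^{\pi i/k},\qquad h=1/k,\qquad t=r/k-\alpha_0,\qquad
 \OO=\C\{t,h\}.
\]
In particular $q^r=m$. Represent $\gamma_1,\ldots,\gamma_n$ by a framed
link $\Gamma\subset M$, and give $\gamma_i$ the color $j_i$. We extend
all invariants to odd functions of each $j_i\in\Z$. They are considered
for large $k$, in a region $t=O(k^{-1/5})$, $j_i=O(k^{1/2})$.

\subsection{A filtration by double points}

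A \emph{singular link} is a framed link $s\subset M$ that meets $\Gamma$
in a finite number $\nu(s)$ of transverse double points. Define
$J_s(r,\mathbf j)$ as the invariant of $K\cup\Gamma\cup s$ divided by
$[r]$, taking the difference of the two resolutions at each double
point. At $\mathbf j=\mathbf1=(1,\ldots,1)$ the link $\Gamma$ is
invisible, and we recover the functions of Section~\ref{sec:skein}.

\begin{lemma}\label{lem:bound}
There is a constant $C_0$, depending only on $K\cup\Gamma$, such that
\[
 |J_s(r,\mathbf j)|\le C_s\,k^{C_0-\nu(s)/2}
\]
for every singular link $s$, all $1\le r<k$ and $j_i=O(k^{1/2})$.
\end{lemma}

\begin{proof}
The colors $1,\ldots,k-1$ are the simple objects of a unitary ribbon
category \cite{Kirillov,Wenzl}. In it, crossings and twists have norm
one, and a cup or cap of color $a$ has norm $[a]^{1/2}\le k^{1/2}$. Fix
a Morse presentation of $K\cup\Gamma$ and add $s$ in general position.
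The cups and caps of $s$ contribute a constant. The double braiding of
the colors $2$ and $j$ has eigenvalues $q^{\pm j-1}$, so a double point
has norm at most $\pi(|j|+1)/k$. Multiply these norms and use $[r]\ge1$.
\end{proof}

Let $L$ be the shift $r\mapsto r+1$, and let $L_i$ be the shift
$j_i\mapsto j_i+1$. Put
\[
 \pp=(L-1)/i,\qquad X_i=L_i+L_i^{-1}.
\]
Let $\MM_\nu$ be the $\OO$-span of the $J_s$ with $\nu(s)\ge\nu$. It is
stable under $L$ by \eqref{eq:shift}. Define
\[
 \FF^w=\sum_{a_1+a_2+4a_3+2\nu\ge w}t^{a_1}\pp^{a_2}h^{a_3}\MM_\nu.
\]
For $f\in\OO$ we have $[\pp,f]\in h\OO L$. Hence each $\FF^w$ is an
$\OO$-module, and $t$ and $\pp$ map $\FF^w$ to $\FF^{w+1}$.

\begin{lemma}\label{lem:filtration}
Let $P$ be a polynomial with complex coefficients such that
$P(x_1,\ldots,x_n,p)\in\nn^e$, where $e\in\{0,1,2\}$. Then
\[
 P(X_1,\ldots,X_n,\pp)\,\FF^w\subset\FF^{w+e}\qquad(w\ge0).
\]
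\end{lemma}

\begin{proof}
Fix $s$ with $\nu$ double points. For a framed link $a\subset M$ in
general position, consider $J_{s\cup a}$ modulo $\FF^{2\nu+2}$. Passing
$a$ through $\Gamma$ changes it by an element of $\MM_{\nu+1}$. Passing
$a$ through $s$ changes it by an element of $h\MM_\nu$, by the Kauffman
relation. The Kauffman relations in $a$ reduce to their values at
$q^{1/2}=1$. Together with \eqref{eq:meridian}, this shows that
$a\mapsto J_{s\cup a}$ defines a $\C\{t\}$-linear map
\[
 \Phi_s:B\longrightarrow\FF^{2\nu}/\FF^{2\nu+2}.
\]
By \eqref{eq:shift} we have $\pp\,\Phi_s(g)=\Phi_s(pg)$.

The operator $X_i$ adds a parallel copy of $\gamma_i$ in color two. A
double point on $\gamma_i$ then becomes the sum of a double point on
$\gamma_i$ and a crossing change with the copy. A term with $d\ge1$ such
crossing changes lies in $h^d\MM_{\nu-d}\subset\FF^{2\nu+2}$. Since
$X_i$ commutes with $\pp$ and $\OO$, it preserves the filtration, and
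$X_i\Phi_s(g)=\Phi_s(x_ig)$.

Write $P(\mathbf x,p)=\sum_{a=0}^et^ap^{e-a}g_a$ with $g_a\in B$. Then
\[
 P(\mathbf X,\pp)J_s\equiv\sum_at^a\pp^{e-a}\Phi_s(g_a)
 \pmod{\FF^{2\nu+2}},
\]
so the left side lies in $\FF^{2\nu+e}$. For a general generator of
$\FF^w$, first commute $P(\mathbf X,\pp)$ past the powers of $t$ and the
coefficient in $\OO$. Each commutator introduces a factor $h$ and
removes at most one factor $t$, so it raises the weight by at least
three.
\end{proof}

\subsection{Test functions}

Put $\delta=k^{-2/5}$. For a Schwartz function
$\phi(t)=\int\hat\phi(\xi)e^{i\xi t}\,d\xi$, define
\[
 \|\phi\|_N=\sum_{a_1+a_2\le N}\int
 \left|\Bigl(\frac{\xi}{k\delta}\Bigr)^{a_1}
       (\delta^{-1}\partial_\xi)^{a_2}\hat\phi(\xi)\right|d\xi,
 \qquad
 \langle G,\phi\rangle=\frac1k\sum_{r:\,|t|\le k^{-1/5}}G(r)\phi(t).
\]
For a quantity depending linearly on $\phi$, the notation $O(k^{-a})$
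means a bound $Ck^{-a}\|\phi\|_N$, with $C$ and $N$ independent of $k$
and $\phi$. An operator $U$ on test functions has \emph{size} $c_k$ if,
for every $N$, there are $C,N'$ with $\|U\phi\|_N\le Cc_k\|\phi\|_{N'}$.

The transpose $\pp^T$ multiplies $\hat\phi$ by $(e^{-i\xi/k}-1)/i$.
Since $k\delta^2\ge1$, the Leibniz rule shows that
\begin{equation}\label{eq:sizes}
 t\text{ and }\pp^T\text{ have size }\delta,\qquad
 \pp^T+\xi/k\text{ has size }\delta^2.
\end{equation}
We also have $|\phi(t)|\le C(1+|t|/\delta)^{-N}\|\phi\|_N$. The boundary
terms produced by transposition at $|t|=k^{-1/5}$ are therefore smaller
than every power of $k$, and we omit them. Lemma~\ref{lem:bound} and the
inequality $\delta\le k^{-1/4}$ now give
\begin{equation}\label{eq:pairing}
 \langle G(\cdot,\mathbf j),\phi\rangle=O(k^{C_0-w/4})
 \qquad(G\in\FF^w),
\end{equation}
uniformly for $|j_i|\le k^{1/2}$. When $\mathbf j$ is not indicated, the
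pairing is taken at $\mathbf j=\mathbf1$. Put $\tau=\sgn\kappa$.

\begin{proposition}\label{prop:inversion}
\begin{enumerate}
\item If $G\in\FF^0$ and $E(\mathbf X)^dG\in\FF^w$ for some $d$, then
$\langle G,\phi\rangle=O(k^{C_0-w/4})$.
\item If $\hat\phi$ is supported where $k\delta\le\tau\xi\le2k\delta$,
then $\langle J,\phi\rangle=O(k^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ be a polynomial in $\mathbf X$ and $\pp$. Its transpose has a
symbol $\mathsf s(\xi,\theta)$, in which $X_i$ becomes $2\cos\theta_i$.
If this symbol does not vanish for real $\theta$ and $\xi$ in the
support of $\hat\phi$, define
\[
 \hat\Psi(\xi,\mathbf j)=\frac{\hat\phi(\xi)}{(2\pi)^n}
 \int_{[0,2\pi]^n}
 \frac{e^{i(\mathbf j-\mathbf1)\cdot\theta}}{\mathsf s(\xi,\theta)^d}
 \,d\theta.
\]
Then $(P^T)^d\Psi$ equals $\phi$ at $\mathbf j=\mathbf1$ and zero
elsewhere. Hence
\begin{equation}\label{eq:transpose}
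 \langle G,\phi\rangle
 =\sum_{|j_i|\le k^{1/2}}
 \langle(P^dG)(\cdot,\mathbf j),\Psi(\cdot,\mathbf j)\rangle
 +\text{boundary terms in }\mathbf j.
\end{equation}

For (1), take $P=E(\mathbf X)$. By Lemma~\ref{lem:elliptic} its symbol
does not vanish in a fixed complex neighborhood of the real torus, so
$\Psi$ decays exponentially in $\mathbf j$. The boundary terms are
negligible, and \eqref{eq:pairing} gives the assertion.

For (2), take
\[
 P=E(\mathbf X)^2(2-X_1-\kappa\pp).
\]
By Lemmas~\ref{lem:tangent} and~\ref{lem:elliptic}, its class lies in
$E^2\mm^2\subset\nn^2$. Lemma~\ref{lem:filtration} gives
$P^dJ\in\FF^{2d}$. The symbol of the last factor of $P^T$ has real part
\[
 \operatorname{Re}(2-2\cos\theta_1)+\kappa\sin(\xi/k).
\]
On the support of $\hat\phi$ this is at least a constant multiple of
$\delta$, provided that $|\operatorname{Im}\theta|\le c\sqrt\delta$ for
a small $c>0$. In this strip $\mathsf s^{-d}$ is bounded by
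$C\delta^{-d}$. The same bound holds after applying powers of
$\delta^{-1}\partial_\xi$, because $k\delta^2\ge1$. Shifting the contour
gives
\[
 \|\Psi(\cdot,\mathbf j)\|_N
 \le C\delta^{-d}e^{-c'\sqrt\delta\,|\mathbf j|}\|\phi\|_N
\]
for some $c'>0$. Since $\sqrt\delta\,k^{1/2}=k^{3/10}$, the boundary
terms in \eqref{eq:transpose} are again negligible. By
\eqref{eq:pairing},
\[
 \langle J,\phi\rangle=O(k^{C_0+n/2-d/2+2d/5}).
\]
Choose $d$ so large that the exponent is at most $-1$.
\end{proof}

\subsection{The inhomogeneous equation}

\begin{proposition}\label{prop:equation}
There are a real number $b$ and an operator
\[
 P=d_K'(\alpha_0)(t+b\,\pp)+P'
\]
such that $\langle PJ-1,\phi\rangle=O(k^{-1})$. Here $P'$ is a finite
complex linear combination of monomials $t^{a_1}\pp^{a_2}h^{a_3}$ with
$a_1+a_2\ge2$ or $a_3\ge1$.
\end{proposition}

\begin{proof}
Let $g=\sum_jc_js_j$ be the combination in
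Proposition~\ref{prop:source}. Its coefficients belong to $\OO$, and
$J_g=1$. Let $g_0\in B$ be its class. By \eqref{eq:source-abelian},
$g_0$ restricts to $d_K(\alpha_0+t)$ on the abelian characters. In
particular $g_0\in\mm$.

Consider the antilinear involution of $B$ that fixes $t$ and all trace
functions. It preserves $\mm$, because $\chi_0$ is real. It fixes $g_0$,
because the symmetry of $c_j$ makes $c_j(m,1)$ real for real $t$. The
space $\mm/\mm^2$ is spanned by the fixed elements $t$ and $2-x_1$, so
$g_0$ is a real combination of them modulo $\mm^2$. Restriction to the
abelian characters identifies the coefficient of $t$. Since $\kappa$ is
real, we obtain
\[
 g_0\equiv d_K'(\alpha_0)(t+bp)\pmod{\mm^2},\qquad b\in\mathbb R.
\]

Fix $d\ge4C_0+4$. By Lemma~\ref{lem:tangent}, every element of $B$ is
congruent modulo $\mm^d$ to a polynomial in $t$ and $p$. For $g_0$ we
can choose this polynomial $P_0$ with constant term zero and with the
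linear part just found. The remainder is a sum of terms
\[
 f(t,\mathbf x)\,t^a\prod_{e=1}^{d-a}
 \bigl(x_{i_e}-x_{i_e}(\chi_0)\bigr),\qquad f\in\C\{t\}[\mathbf x].
\]
Replace $\mathbf x$ by $\mathbf X$ in such a term and apply it to $J$.
By Lemmas~\ref{lem:elliptic} and~\ref{lem:filtration}, the result lies
in $\FF^d$ after multiplication by $E(\mathbf X)^{d-a}$. Its pairing
with $\phi$ is therefore $O(k^{-1})$, by
Proposition~\ref{prop:inversion}(1).

At $\mathbf j=\mathbf1$, two $\OO$-combinations of links with the same
class have invariants that differ by $hJ_{g'}$, for another such
combination $g'$. Thus
\[
 \langle J_g,\phi\rangle
 =\langle P_0(t,\pp)J,\phi\rangle+h\langle J_{g'},\phi\rangle+O(k^{-1}).
\]
Apply the same reduction to $g'$, and continue. After $d$ steps the last
term has a factor $h^d$, and it is $O(k^{-1})$ by \eqref{eq:pairing}.
\end{proof}

\section{The boundary value}\label{sec:limit}

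We solve the transpose of the equation in
Proposition~\ref{prop:equation}. The constant of integration is placed
on the half-line where Proposition~\ref{prop:inversion} shows that $J$
is negligible.

\begin{theorem}\label{thm:fourier}
For Schwartz functions $\phi$,
\[
 d_K'(\alpha_0)\langle J,\phi\rangle
 =-2\pi i\tau\int_{\tau\xi<0}e^{ib\xi^2/2k}\hat\phi(\xi)\,d\xi
 +O(k^{-1/5}).
\]
\end{theorem}

\begin{proof}
Put $\mathsf e(\xi)=e^{ib\xi^2/2k}$. Since $b$ is real and
$\delta^{-1}\partial_\xi\mathsf e=ib(\xi/k\delta)\mathsf e$,
multiplication of $\hat\phi$ by $\mathsf e^{\pm1}$ has size one.
Multiplication of $\phi$ by $t$ acts on $\hat\phi$ as $i\partial_\xi$.
By \eqref{eq:sizes} and the inequality $h\le\delta^2$,
\[
 P^T=d_K'(\alpha_0)D+U_0,\qquad
 D=i\partial_\xi-b\xi/k=\mathsf e^{-1}\,i\partial_\xi\,\mathsf e,
\]
where $U_0$ has size $\delta^2$.

Fix a smooth function $\beta$ of integral one, supported where
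$1\le\tau\xi\le2$, and define $\phi_0$ by
\[
 \hat\phi_0(\xi)=\mathsf e(\xi)^{-1}(k\delta)^{-1}\beta(\xi/k\delta).
\]
Its norms are bounded as $k\to\infty$. For a test function $\phi$, put
$I(\phi)=\int\mathsf e\hat\phi$, and define $\mathsf S\phi$ by
\[
 \widehat{\mathsf S\phi}(\xi)=-i\,\mathsf e(\xi)^{-1}
 \int_{-\infty}^\xi\mathsf e\,\bigl(\hat\phi-I(\phi)\hat\phi_0\bigr).
\]
The integrand has total integral zero. Hence $\mathsf S\phi$ is a
Schwartz function, and $D\mathsf S\phi=\phi-I(\phi)\phi_0$. If a
Schwartz function $g$ has integral zero, its decaying primitive $G$
satisfies $\int|\xi|^a|G|\le\int|\xi|^{a+1}|g|$. Together with
$\delta^{-1}\le k\delta$, this shows that $\mathsf S$ has size
$k\delta=k^{3/5}$. Therefore $U=-U_0\mathsf S$ has size
$k\delta^3=k^{-1/5}$.

By Poisson summation, $\langle1,\psi\rangle=2\pi\hat\psi(0)+O(k^{-1})$.
The location of the support of $\hat\phi_0$ gives
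\[
 \Lambda(\phi):=2\pi\widehat{\mathsf S\phi}(0)
 =-2\pi i\tau\int_{\tau\xi<0}\mathsf e\,\hat\phi,
 \qquad |\Lambda(\phi)|\le2\pi\|\phi\|_0.
\]
Apply Proposition~\ref{prop:equation} to $\mathsf S\phi$ and
Proposition~\ref{prop:inversion}(2) to $\phi_0$. We obtain
\[
 d_K'(\alpha_0)\langle J,\phi\rangle
 =\Lambda(\phi)+\langle J,U\phi\rangle+O(k^{-2/5}).
\]
Now iterate this identity. After $d$ steps the remaining pairing is
$\langle J,U^d\phi\rangle=O(k^{C_0-d/5})$, by \eqref{eq:pairing}. All
other terms except $\Lambda(\phi)$ are $O(k^{-1/5})$. Taking
$d\ge5C_0+1$ proves the theorem.
\end{proof}

It remains to determine the universal sign $\varsigma$, and one knot is
enough for this. For odd $\ell>0$, decomposing the tensor square of the
color $r$ gives the following formula for the positive torus knot
$T(2,\ell)$:
\begin{equation}\label{eq:torus}
 (q^r-q^{-r})J(r)=\sum_{j=0}^{r-1}(-1)^j
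 \bigl(q^{2r-2j-1}-q^{2j+1-2r}\bigr)q^{\ell(j^2+j+1-(2j+1)r)}.
\end{equation}

\begin{lemma}\label{lem:sign}
We have $\tau=\varepsilon$.
\end{lemma}

\begin{proof}
Take the right-handed trefoil, with $\alpha_0=1/6$ and $\varepsilon=-1$.
This root is admissible by Example~\ref{ex:genus-one} below. Choose
$\varphi\ne0$ with $\hat\varphi\ge0$ smooth and supported in $[-2,-1]$,
and put
\[
 \phi(t)=2i\sin(\pi(\alpha_0+t))\,\varphi(t/\delta).
\]
The norms of $\phi$ are bounded. If $\tau=1$, then
Theorem~\ref{thm:fourier} gives a nonzero limit for
$\langle J,\phi\rangle$.

On the other hand, by \eqref{eq:torus} this pairing is a sum over $j$ of
two terms of the form
\[
 \frac{u_j}k\sum_{r>j}\varphi(t/\delta)e^{-i\vartheta r},\qquad
 |u_j|=1,\qquad
 \vartheta=\frac{\pi(6j+1)}k\ \text{ or }\ \frac{\pi(6j+5)}k,
\]
up to negligible tails. The terms with $j>k/6+k^{2/3}$ are negligible.
For $j<k/6-k^{2/3}$, we may extend the sum to all $r\in\Z$ with
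negligible error. It then vanishes by Poisson summation, because
$0<\vartheta<3\pi/2$ and $\varphi(t/\delta)$ has only small negative
frequencies in $r$. For the remaining $O(k^{2/3})$ values of $j$, the
angle $\vartheta$ is close to $\pi$, and Abel summation bounds the inner
sum by a constant. Hence $\langle J,\phi\rangle\to0$, and $\tau=-1$. It
follows that $\varsigma=1$ in Lemma~\ref{lem:tangent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:limit}]
Put $\phi(t)=\varphi(t/\delta)$. Then
$\hat\phi(\xi)=\delta\hat\varphi(\delta\xi)$, and the norms of $\phi$
are bounded. By Lemma~\ref{lem:bound}, the colors with $|t|>k^{-1/5}$
contribute less than every power of $k$. Theorem~\ref{thm:fourier} and
Lemma~\ref{lem:sign} show that the sum in the statement, multiplied by
$d_K'(\alpha_0)$, equals
\[
 -2\pi i\varepsilon\int_{\varepsilon\eta<0}
 e^{ibk^{-1/5}\eta^2/2}\hat\varphi(\eta)\,d\eta+O(k^{-1/5}).
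\]
The exponential can be replaced by one within the same error. Finally,
$\mathrm{p.v.}\!\int e^{i\eta y}\,dy/y=\pi i\sgn\eta$, so
\[
 -2\pi i\varepsilon\int_{\varepsilon\eta<0}\hat\varphi(\eta)\,d\eta
 =\mathrm{p.v.}\!\int\frac{\varphi(y)}y\,dy-\pi i\varepsilon\varphi(0).
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:signature}]
For $\varphi(y)=e^{-y^2}$, the limit in Theorem~\ref{main:limit} is
$-\pi i\varepsilon_K(\alpha_0)/d_K'(\alpha_0)$. The signature vanishes
near $\alpha=0$ and changes by $2\varepsilon_K(\alpha_0)$ at each zero,
which gives the formula. The colored Jones polynomials determine $d_K$
\cite{BG}, so they determine the right side. The lower semicircle is
covered by the symmetry $\sigma_K(\bar x)=\sigma_K(x)$.
\end{proof}

\section{Examples and consequences}\label{sec:examples}

One admissible root suffices for the colored Jones polynomials to detect
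chirality. If $J_{K,r}(Q)=J_{K,r}(Q^{-1})$ for every $r$, then all values
on the unit circle are real. The Gaussian average at an admissible root,
however, has a nonzero imaginary limit.

\begin{example}\label{ex:genus-one}
Every two-bridge knot of genus one is admissible. Its Alexander
polynomial is quadratic up to a unit, and its roots are simple. The
standard Seifert surface is a plumbing of two twisted annuli, and it
gives a presentation with generators $a,b,\mu$ and relations
\[
 \mu a^u\mu^{-1}=a^ub^{\pm1},\qquad
 \mu b^va^{\pm1}\mu^{-1}=b^v,\qquad uv\ne0.
\]
The longitude is the commutator of $a^u$ and $b^va^{\pm1}$, up to
conjugation and inversion.

Let $\rho$ be an irreducible $SU(2)$ representation with
$\rho(\lambda)=1$. If $\rho(a)^u$ or $\rho(b)^v$ were central, the
relations would give $\rho(a)=\rho(b)=1$. These two elements are
therefore noncentral, and they commute, so $\rho(a)$ and $\rho(b)$ lie
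in one maximal torus. By the first relation, $\rho(\mu)$ normalizes this
torus. Irreducibility forces $\tr\rho(\mu)=0$, whereas
$2\cos\pi\alpha_0>0$.
\end{example}

\begin{example}\label{ex:five}
The condition on $SU(2)$ representations cannot be omitted from
Theorem~\ref{main:limit}. The knot $T(2,5)$ has a simple zero at
$\alpha_0=3/10$, with $\varepsilon=-1$. The arc of irreducible
characters that starts at $\alpha=1/10$ has trivial longitude at
$\alpha=3/10$, so this zero is not admissible.

Choose $\varphi$ and $\phi$ as in the proof of Lemma~\ref{lem:sign}, and
let $k$ tend to infinity through multiples of ten. The formula of
Theorem~\ref{main:limit} would give the limit zero for the average of
$(q^r-q^{-r})J(r)$ against $\varphi(t/\delta)$, and it would likewise
make the average of $J(r)$ against $\varphi(t/\delta)$ tend to zero.
Both averages can be computed from \eqref{eq:torus}.

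The frequency in $r$ of the $j$th term is now $-10\pi j/k+O(1/k)$, and
it passes through $-2\pi$ inside the range of summation. Poisson
summation retains the indices $j=k/5+a$ with $a<0$ of order $k^{2/5}$.
The terms near $j=3k/10$ are bounded by Abel summation as before. For
the retained indices and $t=O(\delta)$, the summand in \eqref{eq:torus}
is
\[
 2\sin(\pi/5)\,e^{-10\pi iat}(1+o(1)).
\]
Summing over $r$ and then over $a$ gives
\[
 \langle J,\phi\rangle\longrightarrow
 \frac25\sin\frac\pi5\int\hat\varphi(\eta)\,d\eta\ne0.
\]
The factor $1/(q^r-q^{-r})$ is smooth near $t=0$, and the same
computation with this factor gives the nonzero limit
\[
 \langle J,\varphi(t/\delta)\rangle\longrightarrow
 \frac{\sin(\pi/5)}{5i\sin(3\pi/10)}\int\hat\varphi(\eta)\,d\eta.
\]
The average at this root therefore contains a term in addition to the
boundary value of $1/\Delta_K$.
\end{example}

\end{document}
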